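\documentclass[a4paper,pra,onecolumn,notitlepage]{revtex4-1}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\R}{\mathbb{R}}

\begin{document}

\title{Hard-core bosons in quasiperiodic potentials with mobility edges:
exact decay laws, quasi-condensation and entanglement}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine rigorously the long-distance behavior of the ground state of hard-core bosons in a one-dimensional analytic quasiperiodic potential with a Diophantine frequency. The results hold at any potential strength and for almost every chemical potential $\mu$. If the single-particle Lyapunov exponent $\gamma(\mu)$ vanishes, the one-body density matrix is asymptotic to $A_xA_y|x-y|^{-1/2}$ with a positive quasiperiodic amplitude. The largest natural orbital occupation is then of order $\sqrt{N_b}$, and a block of $L_D$ sites has entropy $\frac13\ln L_D+O(1)$. If $\mu$ is in the spectrum and $\gamma(\mu)>0$, the density matrix decays exponentially with optimal rate exactly $\gamma(\mu)$, however many extended states are filled. This proves and sharpens a dichotomy found numerically by Ribeiro, Haque and Lazarides, and settles their question about the decay exponent.
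\end{abstract}

\maketitle

\section{Introduction}

A quasiperiodic potential can localize a particle on a chain, but unlike a random potential it need not do so \cite{AA}. Extended and localized states can also coexist in one spectrum, separated by mobility edges \cite{DasSarma,Wang}. It is then natural to ask which of these states control the coherence of an interacting Bose gas.

Ribeiro, Haque and Lazarides \cite{RHL} studied this question numerically for hard-core bosons (HCB). They found a quasi-condensate when the Fermi level of the Jordan-Wigner fermions lies among extended states, and an insulator when it lies among localized ones. They left open why the states below the Fermi level do not matter. They also left open whether the exponent $\alpha$ of the off-diagonal decay, for which their fits gave values from $0.5$ to $0.7$, tends to $1/2$. Later numerics \cite{Riche} support the value $1/2$, as do field-theoretic arguments \cite{Haldane,Brun}.

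Proofs of $\alpha=1/2$ for the uniform gas rest on Toeplitz determinants \cite{Lenard,DIK}, a structure that the potential destroys. Renormalization group methods control weak quasiperiodic modulations for observables that are local in the fermions \cite{Mastropietro}, but the bosonic density matrix contains a Jordan-Wigner string. We know of no earlier proof of $\alpha=1/2$ for a nonconstant incommensurate potential, even a weak one. The situation is similar for the logarithmic growth of entanglement, which is established for uniform and periodic systems \cite{Jin,Pfirsch}. More is known about insulators. Exponential decay of string correlations \cite{KleinPerez,SW} and the area law \cite{EPS,PS} have been derived from single-particle localization bounds, and for random potentials localization at the Fermi level alone makes the Fermi projection decay \cite{AG}.

In this article we prove the dichotomy of Ref.~\cite{RHL} for analytic potentials of any strength, and obtain the exact decay law on each side. Our main result is the full leading asymptotics of the density matrix in the extended regime. The main tool is an identity that trades the string for the determinant of a positive matrix, which we can evaluate without translation symmetry.

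Section \ref{sec:model} introduces the model and this identity, and Section \ref{sec:results} states the results. Sections \ref{sec:ext} and \ref{sec:loc} treat the density matrix in the two regimes. Section \ref{sec:ent} treats the entanglement entropy.

\section{Model and Method}\label{sec:model}

We consider HCB with unit hopping,
\[
H=-\sum_n(b_n^\dagger b_{n+1}+b_{n+1}^\dagger b_n)+\sum_n[V(n)-\mu]\,b_n^\dagger b_n,\qquad b_n^2=0,
\]
in the potential
\begin{equation}\label{eq:V}
V(n)=v(\theta+n\omega).
\end{equation}
Here $v$ is real analytic with period $1$, and $\omega$ is Diophantine: $\dist(j\omega,\mathbb Z)\ge c|j|^{-C}$ for $j\neq0$. This class contains the Aubry-Andr\'e (AA) model and the models EAA-1 and EAA-2 of Ref.~\cite{RHL}. Their frequencies are $(\sqrt5-1)/2$ and $0.7/2\pi$, and the latter is Diophantine because $\pi$ is \cite{Mahler}. We also consider the remaining model of that work, EAA$'$, for which $V(n)=V_1\cos(2\pi\omega n^{0.7})$, $n\geq1$.

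The Jordan-Wigner fermions have the single-particle Hamiltonian
\[
(h\phi)_n=-\phi_{n+1}-\phi_{n-1}+[V(n)-\mu]\phi_n .
\]
The ground state fills the range of $P=\chi(h\le0)$. We put $G=2P-1$ and $R(z)=(h-z)^{-1}$. Then $G^2=1$ and $Gh=-|h|$, and in the absence of a zero mode
\begin{equation}\label{eq:sign}
G=-\frac2\pi\int_0^\infty\re R(i\eta)\,d\eta .
\end{equation}
Sets used as subscripts denote submatrices. For $x<y$ the density matrix $\rho^B_{xy}=\av{b_x^\dagger b_y}$ satisfies
\begin{equation}\label{eq:LSM}
\rho^B_{xy}=\tfrac12\left|\det G_{[x,y-1],[x+1,y]}\right|\ \ge\ |P_{xy}| .
\end{equation}
The equality is from Ref.~\cite{LSM}. The inequality holds because the bosonic wave function is the modulus of the fermionic one. We work on the infinite chain, as a limit of finite ones, unless a label $L$ indicates the open chain $[1,L]$. The latter holds $N_b=\tr P_L$ bosons. The natural orbital occupations $\lambda_0\ge\lambda_1\ge\dots$ are the eigenvalues of the density matrix.

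For the potentials \eqref{eq:V}, let $\gamma(E)$ be the Lyapunov exponent at energy $E$ and $\nu(E)$ the integrated density of states. They obey the Thouless formula $\gamma(z)=\int\ln|z-E|\,d\nu(E)$; see Ref.~\cite{Teschl} for such standard facts. We define the extended region as $\Sigma_e=\{E:\gamma(E)=0\}$, which is an essential support of the absolutely continuous spectrum. The localized region $\Sigma_l$ is the rest of the spectrum.

Throughout, $r=y-x$, $I=[x,y]$ and $J=[x+1,y-1]$. The positive constants $c,C$ may change from line to line and never depend on $x$, $y$ or $L$. The trace norm is $\|\cdot\|_1$.

We now derive the identity on which our method is based. It holds for any bounded potential, on finite or infinite chains. Let $u^1,u^2$ be real solutions of $hu=0$, and write $u_n=(u_n^1,u_n^2)^T$, normalized by $\det(u_n,u_{n+1})=1$. Their restrictions to $I$ span the orthogonal complement of $h\R^J$ in $\R^I$. Let $f_0^1,f_0^2$ be the dual basis of this complement, $\langle f_0^j,u^k\rangle=\delta_{jk}$. The matrix $|h|_J$ is positive definite, since $h$ is injective on $\R^J$. We can therefore define
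\begin{equation}\label{eq:f}
f^j=f_0^j+h\phi^j,\qquad \phi^j=(|h|_J)^{-1}(Gf_0^j)_J .
\end{equation}
Then $f^j$ is supported in $I$, $Gf^j$ vanishes on $J$, and $\langle f^j,u^k\rangle=\delta_{jk}$. We claim that for any strictly increasing sequence $t_n$, viewed as a diagonal matrix,
\begin{equation}\label{eq:identity}
\rho^B_{xy}=\frac{|W|\,\det|h|_J}{2(t_y-t_x)},\qquad W=\langle f^1,[t,G]f^2\rangle .
\end{equation}

To prove this, note that $\delta_x,\delta_{x+1},h\delta_{x+1},\dots,h\delta_{y-1}$ is a triangular basis of $\R^I$ with determinant $\pm1$. Modulo $h\R^J$ we have $\delta_n=\sum_ju^j_nf^j$. Hence the map $(\phi,\xi)\mapsto h\phi+\xi_1f^1+\xi_2f^2$ from $\R^J\oplus\R^2$ to $\R^I$ has determinant $\pm1$. Compose it with $f\mapsto((Gf)_J,(Gf)_x,f_x)$, whose determinant is $\pm2\rho^B_{xy}$ by Eq.~\eqref{eq:LSM}. The composition is block triangular, so that
\[
2\rho^B_{xy}=|w_x|\det|h|_J,\qquad w_n=f^1_n(Gf^2)_n-f^2_n(Gf^1)_n .
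\]
Only $w_x$ and $w_y$ can be nonzero, and $\sum_nw_n=0$ because $G$ is symmetric. Thus $W=\sum_nt_nw_n=(t_x-t_y)w_x$, which proves Eq.~\eqref{eq:identity}.

The first map still has determinant $\pm1$ if $f^j$ is replaced by $f_0^j$. Taking its Gram determinant gives a second identity,
\begin{equation}\label{eq:gram}
(\det B)^2=\det\sum_{n\in I}u_nu_n^T,\qquad B=[(h^2)_J]^{1/2}.
\end{equation}

\section{Ground-state properties}\label{sec:results}

We characterize the ground state by the off-diagonal decay, the natural orbital occupations, and the entanglement entropy $S_D$ of a block $D$ of $L_D$ sites. ``Almost every'' refers to Lebesgue measure.

\begin{theorem}\label{th:ext}
Let $V$ be given by Eq.~\eqref{eq:V}. For almost every $\mu\in\Sigma_e$ there is a continuous periodic function $A>0$ such that the following hold for every $\theta$.

(a) As $r\to\infty$, uniformly in $x$,
\begin{equation}\label{eq:main}
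\rho^B_{xy}=\frac{A(\theta+x\omega)\,A(\theta+y\omega)}{|x-y|^{1/2}}\,[1+o(1)] .
\end{equation}

(b) On the open chain, let $d$ be the distance from $I$ to the ends. Then $\rho^{B,L}_{xy}/\rho^B_{xy}\to1$ as $r\to\infty$ and $r/d\to0$. Moreover $c\sqrt{N_b}\le\lambda_0\le C\sqrt{N_b}$ for large $L$.

(c) The eigenvalues of the infinite-chain matrix $\rho^B$ restricted to $[1,L]$ satisfy $\lambda_n/\sqrt L\to\beta_n\int_0^1A^2$ for each $n$, where $\beta_n$ are the eigenvalues of the kernel $|s-s'|^{-1/2}$ on $[0,1]$.

(d) $S_D=\frac13\ln L_D+O(1)$.
\end{theorem}

Thus $\alpha=1/2$ and the central charge is $1$. Since $\beta_n\sim\sqrt{2/n}$ \cite{Rosenblatt}, the exponent $\kappa$ in $\lambda_n\propto n^{-\kappa}$ is also $1/2$ when the limit in (c) is taken first. The finite-size fits of Ref.~\cite{RHL} gave model-dependent values for it.

\begin{theorem}\label{th:loc}
Let $V$ be given by Eq.~\eqref{eq:V}. There is $p=p(\omega)$ such that the following hold for every $\theta$ and almost every $\mu$ with $\gamma(\mu)>0$.

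(a) For every $\epsilon>0$ and all $x<y$,
\begin{equation}\label{eq:loc}
\rho^B_{xy}\le\exp\left\{C_\epsilon\ln^p(2+|x|)-[\gamma(\mu)-\epsilon]\,r\right\}.
\end{equation}
On the open chain the same bound holds with $L$ in place of $|x|$, and $\lambda_0\le C\ln^p(2+L)$.

(b) If $\mu\in\Sigma_l$, no bound of the form \eqref{eq:loc} holds with a rate larger than $\gamma(\mu)$.

(c) The average of $S_D$ over $\theta$ is bounded uniformly in $L_D$.
\end{theorem}

In the sense of (a) and (b), the correlation length is exactly $1/\gamma(\mu)$.

We deduce Theorem \ref{th:ext} from a criterion that involves a single energy and does not require quasiperiodicity. It asks for a current-carrying wave at the Fermi level whose backscattering sums stay bounded:
\begin{equation}\tag{E}
h\psi=0,\qquad \im(\bar\psi_n\psi_{n+1})=1,\qquad \sup_{x\le y}\Big|\sum_{n=x}^y\psi_n^2\Big|<\infty .
\end{equation}
These conditions imply $c\le|\psi_n|\le C$. We define the travel time $t_n$ by $t_{n+1}-t_n=\tau_n=|\psi_n|^2/2$.

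\begin{theorem}\label{th:gen}
Let $V$ be any bounded potential for which {\rm(E)} holds. There are amplitudes $c\le A_n^\pm\le C$ such that, as $r\to\infty$ and uniformly in $x$,
\begin{equation}\label{eq:gen}
\rho^B_{xy}=A_x^+A_y^-\,(t_y-t_x)^{-1/2}\,[1+o(1)] .
\end{equation}
Parts (b) and (d) of Theorem \ref{th:ext} hold as well. Condition {\rm(E)} holds for EAA$'$, suitably continued to $n\le0$, whenever $|\mu|<2-|V_1|$.
\end{theorem}

\section{Extended regime}\label{sec:ext}

Until Section \ref{sec:models} we assume (E) and take $r$ large. We choose $u_n=(\re\psi_n,\im\psi_n)^T$ and put $\ell=t_{y+1}-t_x$, which is comparable to $r$. By (E) and Eq.~\eqref{eq:gram},
\begin{equation}\label{eq:detB}
\sum_{n\in I}u_nu_n^T=\ell\,\mathbf 1+O(1),\qquad \det B=\ell+O(1),\qquad \|f_0^j\|\le Cr^{-1/2}.
\end{equation}
In view of Eq.~\eqref{eq:identity}, it remains to find $W$ and $\det|h|_J/\det B$.

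\subsection{Solutions near the Fermi level}

Write an arbitrary sequence as $\phi_m=g_n^+\psi_m+g_n^-\bar\psi_m$ for $m=n-1,n$. Then
\begin{equation}\label{eq:var}
g^+_{n+1}-g^+_n=\tfrac i2\bar\psi_n(h\phi)_n,\qquad g^-_{n+1}-g^-_n=-\tfrac i2\psi_n(h\phi)_n .
\end{equation}
If $\phi$ is supported in $J$, summation gives $|\phi_n|\le C\sqrt r\|h\phi\|$. Therefore
\begin{equation}\label{eq:poincare}
c/\ell\le B\le C .
\end{equation}

Next let $h\phi=i\eta\phi$ with $0<\eta\le\eta_0$, where $\eta_0$ is a small constant. By (E) there is a bounded sequence with $q_{n+1}-q_n=\psi_n^2/2$. In the variables $\tilde g^+=g^++\eta\bar qg^-$ and $\tilde g^-=g^--\eta qg^+$, Eq.~\eqref{eq:var} becomes
\[
\tilde g_{n+1}=\left[\operatorname{diag}(1-\eta\tau_n,\,1+\eta\tau_n)+O(\eta^2)\right]\tilde g_n .
\]
The ratio $\xi_n=|\tilde g_n^-/\tilde g_n^+|$ obeys $\xi_n\le(1-c\eta)\xi_{n+1}+C\eta^2$ when $\xi_{n+1}\le1$. A cone $\xi\le C\eta$ is thus invariant under backward iteration, and by compactness some solution stays in it for all $n$. The same argument applies in the other direction. We obtain solutions, normalized at any chosen site $m$,
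\begin{equation}\label{eq:psipm}
\psi^+_n=[\psi_n+O(\eta)]\,e^{-\eta(t_n-t_m)+O(\eta^2|n-m|)},\qquad
\psi^-_n=[\bar\psi_n+O(\eta)]\,e^{\eta(t_n-t_m)+O(\eta^2|n-m|)} .
\end{equation}
Their Wronskian $\psi^-_{n+1}\psi^+_n-\psi^-_n\psi^+_{n+1}$ is $-2i+O(\eta)$. Hence, for $n\le m$ and $\eta\le\eta_0$,
\begin{equation}\label{eq:R}
R(i\eta)_{nm}=\tfrac i2\bar\psi_n\psi_m\,e^{-\eta(t_m-t_n)}+O(\eta e^{-c\eta(m-n)}).
\end{equation}
For $\eta\ge\eta_0$ we use the Combes-Thomas bound, obtained by conjugating $h$ with $(1+\eta/4)^n$. Together these give
\begin{equation}\label{eq:CT}
|R(i\eta)_{nm}|\le C(1+\eta)^{-1}(1+c\eta)^{-|n-m|}\qquad(\eta>0).
\end{equation}
No solution at $\eta=0$ decays, so Eq.~\eqref{eq:sign} applies and yields, for $n\ne m$,
\begin{equation}\label{eq:G}
G_{nm}=\frac{\det(u_n,u_m)}{\pi(t_m-t_n)}+O(|n-m|^{-2}).
\end{equation}

\subsection{Reduction to the boundary}

For real $\phi$ define $Y_n\in\R^2$ by $\phi_m=u_m\cdot Y_n$ for $m=n-1,n$. Let $Q\phi=(Y_x,Y_{y+1})\in\R^4$. This encodes $\phi$ on $x-1,x,y,y+1$, the only sites to which $h^2$ couples $J$. Hence $(h^2)_{J,J^c}=\Xi Q$ for a bounded map $\Xi:\R^4\to\R^J$. We introduce the positive $4\times4$ matrix measure $d\sigma(a)=\Xi^T\chi(B\in da)\,\Xi$ and the matrix
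\[
\Gamma(\eta)=\eta\,Q(h^2+\eta^2)^{-1}Q^T=Q\,\im R(i\eta)\,Q^T .
\]
It is bounded for all $\eta>0$. For $\eta\le\eta_0$, Eq.~\eqref{eq:R} gives, in $2\times2$ blocks,
\begin{equation}\label{eq:Gamma}
\Gamma(\eta)=\frac12\begin{pmatrix}1&e^{-\eta\ell}\\ e^{-\eta\ell}&1\end{pmatrix}+O(\eta).
\end{equation}

The minimum of $\|h\phi\|^2+\eta^2\|\phi\|^2$ at fixed $Q\phi$ is the quadratic form of $\eta\Gamma^{-1}$. The minimization splits into two independent problems, so $\eta\Gamma^{-1}=\Lambda_{\rm in}+\Lambda_{\rm out}$. Here $\Lambda_{\rm in}$ comes from the terms $\sum_I(h\phi)_n^2+\eta^2\sum_J\phi_n^2$, and $\Lambda_{\rm out}$ from all the others. Completing the square gives
\begin{equation}\label{eq:stieltjes}
0\le\Lambda_{\rm in}(\eta)=\Lambda_\infty-\int\frac{d\sigma(a)}{a^2+\eta^2},
\end{equation}
where $\Lambda_\infty$ is bounded and independent of $\eta$. Clearly $\Lambda_{\rm out}\ge c\eta^2$.

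For $\eta\le\eta_0$ the minimizer on the right half-line is $\phi=\re(z\psi^+)$ with $z\in\mathbb C$, since this solves $(h^2+\eta^2)\phi=0$, decays, and can match any boundary data. Normalize $\psi^+$ at $y$. Then $|Y_{y+1}|=|z|[1+O(\eta)]$ and $(h\phi)_n^2+\eta^2\phi_n^2=\eta^2|z\psi_n^+|^2$, while $\sum_{n\ge y}|\psi_n^+|^2=\eta^{-1}+O(1)$. The left half-line is the same, so $\Lambda_{\rm out}=\eta\mathbf 1+O(\eta^2)$. Inverting Eq.~\eqref{eq:Gamma} and subtracting, we find
\begin{equation}\label{eq:Lin}
\Lambda_{\rm in}(\eta)=\frac{\eta}{\sinh\eta\ell}\begin{pmatrix}\cosh\eta\ell&-1\\-1&\cosh\eta\ell\end{pmatrix}+O(\eta^2),\qquad \ell^{-1}\le\eta\le\eta_0 .
\end{equation}
In particular $\Lambda_{\rm in}\le C\eta$ and $\Lambda_{\rm in}\le C\Lambda_{\rm out}$ for all $\eta\ge1/\ell$.

These bounds have two consequences. First, Eq.~\eqref{eq:stieltjes} gives $\Lambda_{\rm in}(2\eta)-\Lambda_{\rm in}(\eta)\ge\frac3{10}\eta^{-2}\sigma([0,\eta])$. With Eq.~\eqref{eq:poincare} this implies
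\begin{equation}\label{eq:growth}
\sigma([0,a])\le Ca^3\quad(a>0),\qquad \operatorname{supp}\sigma\subset[c/\ell,C].
\end{equation}
Second,
\begin{equation}\label{eq:coercive}
|h|_J\ge c_0B
\end{equation}
for a constant $0<c_0<1$. To see this we use the $K$-functional argument of interpolation theory. Fix $\phi\in\R^J$ and $\eta\ge1/\ell$, and let $\chi$ minimize $\mathcal E(\chi)=\|h\chi\|^2+\eta^2\|\phi-\chi\|^2$. The minimum is $\eta^2\langle\phi,h^2(h^2+\eta^2)^{-1}\phi\rangle$. It is at least $Q\chi\cdot\Lambda_{\rm out}Q\chi$, because $\phi$ vanishes off $J$. On $J$, subtract from $\chi$ the inner minimizer with data $Q\chi$, and extend the result by zero. This gives $\tilde\chi\in\R^J$ with
\[
\mathcal E(\tilde\chi)\le2\mathcal E(\chi)+2\,Q\chi\cdot\Lambda_{\rm in}Q\chi\le C\mathcal E(\chi).
\]
Minimizing over $\R^J$ we conclude that $B^2(B^2+\eta^2)^{-1}\le C[h^2(h^2+\eta^2)^{-1}]_J$. Integration over $\eta\ge1/\ell$ gives $B\arctan(\ell B)\le C|h|_J$, and Eq.~\eqref{eq:coercive} follows from Eq.~\eqref{eq:poincare}.

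\subsection{The factor $W$}

We first show that $f^j$ has small norm, by an argument of Sneiberg \cite{Sneiberg}. Let
\[
M(z)=B^{z-1/2}\,|h|_J\,B^{-z-1/2}.
\]
Operator concavity gives $(|h|^{2s})_J\le B^{2s}$ for $0\le s\le1$. Writing $|h|=|h|^{1/2-z}|h|^{1/2+z}$, we get $\|M(z)\|\le1$ for $|z|\le\frac12$. The Schwarz lemma then gives $\|M(z)-M(0)\|\le4|z|$. Since $M(0)\ge c_0$, we have $\|M(\delta)^{-1}\|\le2/c_0$ for $\delta=c_0/8$. By Eq.~\eqref{eq:f},
\[
B^{1/2+\delta}\phi^j=M(\delta)^{-1}B^{\delta-1/2}(Gf_0^j)_J ,
\]
and this has norm $O(r^{-\delta})$ by Eqs.~\eqref{eq:detB} and \eqref{eq:poincare}. As $\|h\phi^j\|=\|B\phi^j\|$, it follows that
\begin{equation}\label{eq:fnorm}
\|f^j\|\le Cr^{-\delta},\qquad\|\phi^j\|\le Cr^{1/2}.
\end{equation}

By Eq.~\eqref{eq:G}, $[t,G]_{nm}$ equals $-\det(u_n,u_m)/\pi$ plus a remainder whose norm on $\R^I$ is $O(\ln r)$. The first term is evaluated exactly by $\langle f^j,u^k\rangle=\delta_{jk}$. Therefore
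\begin{equation}\label{eq:W}
W=-1/\pi+O(r^{-2\delta}\ln r).
\end{equation}

\subsection{The determinant}\label{sec:det}

We apply $|h|=\frac2\pi\int_0^\infty[1-\eta^2(h^2+\eta^2)^{-1}]\,d\eta$, and the same formula for $B$. Block inversion of $h^2+\eta^2$ gives
\[
B-|h|_J=\frac2\pi\int_0^\infty\eta\,(B^2+\eta^2)^{-1}\,\Xi\,\Gamma(\eta)\,\Xi^T(B^2+\eta^2)^{-1}d\eta .
\]
Put $\eta=e^s$. Then $1-M(0)=\mathcal A\mathcal A^T$, where $\mathcal A:L^2(\R,ds;\R^4)\to\R^J$ has kernel $\sqrt{2/\pi}\,\eta\,B^{-1/2}(B^2+\eta^2)^{-1}\Xi\,\Gamma^{1/2}$. With $K=\mathcal A^T\mathcal A$, Eqs.~\eqref{eq:identity}, \eqref{eq:detB}, \eqref{eq:coercive} and \eqref{eq:W} give
\begin{equation}\label{eq:fred}
\rho^B_{xy}=\frac{1+o(1)}{2\pi}\det(1-K),\qquad 0\le K\le1-c_0 .
\end{equation}
The kernel is
\begin{equation}\label{eq:K}
K(s,s')=\frac2\pi\,\Gamma(\eta)^{1/2}\int\frac{\eta\eta'\,d\sigma(a)}{a(a^2+\eta^2)(a^2+\eta'^2)}\;\Gamma(\eta')^{1/2}.
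\end{equation}
The integrand equals $a^{-3}d\sigma/[4\cosh(s-\ln a)\cosh(s'-\ln a)]$. By Eq.~\eqref{eq:growth}, $a^{-3}d\sigma$ has bounded mass on each unit interval of $\ln a$. With $T=\ln\ell$ we obtain
\begin{equation}\label{eq:Kbound}
|K(s,s')|\le Ce^{-c|s-s'|-c\dist(s,[-T,0])}.
\end{equation}
We examine $K$ inside the interval $[-T,0]$ and near each of its ends.

\emph{Intermediate scales.} The model values $\Gamma=\frac12$ and $d\sigma_*=\frac2\pi a^2da$ turn Eq.~\eqref{eq:K} into $k(s-s')\mathbf 1$, where
\[
k(s)=\frac{s}{\pi^2\sinh s},\qquad \hat k(\xi)=\int k(s)e^{i\xi s}ds=\frac1{2\cosh^2(\pi\xi/2)} .
\]
Let $K_*$ be this convolution operator truncated to $[-T,0]$, and let $\Delta=K-K_*$. We claim that
\begin{equation}\label{eq:Delta}
|\Delta(s,s')|\le C\left(e^{-c|s|}+e^{-c|s+T|}\right)e^{-c|s-s'|}.
\end{equation}
Put $b=\min(|s|,|s+T|)$ and $\epsilon=1/100$. By Eq.~\eqref{eq:Kbound}, it suffices to prove $\Delta=O(e^{-cb})$ when $s\in[-T,0]$, $b$ is large, and $|s-s'|\le\epsilon b$.

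For $|\ln\sqrt\lambda-s|\le b/2$, Eqs.~\eqref{eq:Gamma} and \eqref{eq:Lin} give $\Gamma(\sqrt\lambda)=\frac12+O(e^{-b/2})$ and $\Lambda_{\rm in}(\sqrt\lambda)=\sqrt\lambda\,[1+O(e^{-b/2})]$. The third $\lambda$-derivative of $\Lambda_{\rm in}(\sqrt\lambda)$ is $O(\lambda^{-5/2})$ by Eqs.~\eqref{eq:stieltjes} and \eqref{eq:growth}. Comparing its second derivative with a second difference of step $e^{-b/6}\lambda$, we get
\begin{equation}\label{eq:third}
\int\frac{d\sigma-d\sigma_*}{(a^2+\lambda)^3}=O(e^{-b/6}\lambda^{-3/2}),\qquad|\ln\sqrt\lambda-s|\le b/3 .
\end{equation}
Now rescale so that $\eta=1$, and insert $1/a=\frac2\pi\int_0^\infty d\zeta/(a^2+\zeta^2)$ into Eq.~\eqref{eq:K}. By Feynman's formula, the product of the three factors $(a^2+\lambda_i)^{-1}$ is an average of $(a^2+\lambda)^{-3}$ over convex combinations $\lambda$ of $1,\eta'^2,\zeta^2$. By Eq.~\eqref{eq:third}, the range $|\ln\zeta|\le\epsilon b$ contributes $O(e^{5\epsilon b-b/6})$ to the difference between the integrals for $\sigma$ and $\sigma_*$. The rest of the $\zeta$ integral is at most $Ce^{-\epsilon b/2}(a^{1/2}+a^{-1/2})/a$. By Eq.~\eqref{eq:growth} it contributes $O(e^{-\epsilon b/2})$ for either measure. This proves Eq.~\eqref{eq:Delta}.

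\emph{The lattice scale.} Fix $s,s'$ and let $r\to\infty$. The off-diagonal blocks of $\Gamma$ vanish by Eq.~\eqref{eq:CT}. Since $h^2$ has finite range, each moment $\int a^{2j}d\sigma=\Xi^TB^{2j}\Xi$ is eventually block diagonal. Its blocks are the moments of the analogous measures for the half-lines $J=(x,\infty)$ and $J=(-\infty,y)$. We approximate the integrand of Eq.~\eqref{eq:K} by polynomials in $a^2$, using Eq.~\eqref{eq:growth} near $a=0$. It follows that $K-K_x^+\oplus K_y^-\to0$ at $(s,s')$, uniformly in $x$. Here $K_x^+$ and $K_y^-$ are the $2\times2$ kernels \eqref{eq:K} built from the half-line measures and the diagonal blocks of $\Gamma$. Each depends on one endpoint only.

\emph{The scale of the separation.} Fix $s+T$ and $s'+T$. Then $\Gamma$ converges by Eq.~\eqref{eq:Gamma}. The measures $\ell^3\sigma(\cdot/\ell)$ obey the growth bound \eqref{eq:growth}. For any vague limit point, Eqs.~\eqref{eq:stieltjes} and \eqref{eq:Lin} fix the integral of $(a^2+\lambda)^{-1}-(a^2+\lambda')^{-1}$ for all $\lambda,\lambda'\ge1$. These integrals determine the measure. Hence $K$ converges, uniformly in $x$, to a kernel that does not depend on the potential.

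We now combine the three regimes, in the spirit of the localization method for Toeplitz determinants \cite{Basor}. Write
\[
\ln\frac{\det(1-K)}{\det(1-K_*)}=-\sum_{m\ge1}\frac1m\sum_{j=0}^{m-1}\tr\left(K^j\Delta K_*^{m-1-j}\right).
\]
By Eqs.~\eqref{eq:Kbound} and \eqref{eq:Delta}, $|\tr\Delta|\le C$ and $\|K\Delta\|_1\le\int\|K(\cdot,s)\|_2\|\Delta(s,\cdot)\|_2\,ds\le C$. The same holds for $\Delta K_*$. The $m$th term is therefore at most $C\max(1-c_0,\frac12)^m$, and we may take limits term by term.

Each trace is an $m$-fold integral. Split it according to whether the first argument of $\Delta$ is above or below $-T/2$, and in the second part shift all variables by $T$. Equations \eqref{eq:Kbound} and \eqref{eq:Delta} give integrable majorants for both parts. By dominated convergence, the first part is a function of $x$ plus a function of $y$ plus $o(1)$, and the second tends to a constant. Thus
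\[
\ln\det(1-K)=\ln\det(1-K_*)+a_x^++a_y^-+o(1)
\]
with bounded $a_n^\pm$, uniformly in $x$.

Finally, $k$ is smooth, even and exponentially decaying, with $\int|k|<1$. For such kernels Kac's theorem \cite{Kac} gives the logarithm of the truncated determinant as $\frac T{2\pi}\int\ln(1-\hat k)\,d\xi+\text{const}+o(1)$. We have four channels, and $\int_\R\ln(1-\sin^2\vartheta/\cosh^2s)\,ds=-2\vartheta^2$ for $|\vartheta|\le\pi/2$. Taking $\vartheta=\pi/4$,
\[
\ln\det(1-K_*)=-\tfrac12\ln\ell+\text{const}+o(1).
\]
Together with Eq.~\eqref{eq:fred}, this proves Eq.~\eqref{eq:gen}.

\subsection{Open chains}

Let $r/d$ be small and $\partial=\{0,L+1\}$. On $[1,L]$ the difference $R_L-R=-R_{\cdot,\partial}(R_\partial)^{-1}R_{\partial,\cdot}$ has rank at most two. For $\eta\ge\eta_1=1/d$ we have $\im R_\partial\ge c/(1+\eta)$; for small $\eta$ this follows from Eq.~\eqref{eq:R}, and otherwise from the boundedness of $h$. So the entries of $R_L-R$ on $I$ are at most $C(1+c\eta)^{-d}$. For $\eta<\eta_1$ they are at most $C\eta_1/\eta$, by the spectral theorem and the inequality
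\[
\left|\frac1{E-i\eta}-\frac1{E-i\eta_1}\right|\le\frac{\eta_1}\eta\,\im\frac1{E-i\eta_1}.
\]

Let $F_k=(h_L^kG_L-h^kG)_I$. For $k=1,2$ it equals $-\frac2\pi\int\re[(i\eta)^k(R_L-R)_I]\,d\eta$. For $k=0$ the part $\eta>\eta_1$ of this integral has entries $O(1/d)$. What remains of $G$, or of $G_L$ including a possible zero mode, is a function of the energy of the form
\[
-\frac{2\eta_1}\pi\re\frac1{E-i\eta_1}+O\Big(\eta_1\im\frac1{E-i\eta_1}\Big),
\]
so its entries are also $O(1/d)$. Hence
\[
\|F_0\|\le Cr/d,\qquad\|F_k\|_1\le Cr/d^{k+1}\quad(k=1,2).
\]

Since $|h_L|_J=|h|_J-(F_1)_J$ and $|h|_J\ge c/r$, the determinant in Eq.~\eqref{eq:identity} changes by a factor $1+O(r^2/d^2)$. The matrix $M(\delta)$ changes by $O(r^2/d^2)$. So the vectors $f^j$ of the open chain also obey Eq.~\eqref{eq:fnorm}, and Eq.~\eqref{eq:W} holds for $\langle f^1,[t,G]f^2\rangle$. Because $[t,h]$ is bounded, both $f^j$ and $(t-t_x)f^j/r$ have the form $g+h\phi$ with $g\in\R^I$, $\phi\in\R^J$, $\|g\|\le Cr^{-1/2}$ and $\|\phi\|\le Cr^{1/2}$. Therefore
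\[
|\langle f^1,[t,G_L-G]f^2\rangle|\le C\sum_{k=0}^2r^k\|F_k\|\le Cr/d .
\]
This proves $\rho^{B,L}_{xy}/\rho^B_{xy}\to1$.

For a small fixed $\epsilon$, it follows that $\rho^{B,L}_{xy}$ is comparable to $r^{-1/2}$ when $C\le r\le\epsilon d$. A constant trial vector on a central block of length $\epsilon L/4$ gives $\lambda_0\ge c\sqrt L$. For the upper bound, partition the chain into single sites near the ends and blocks of length at most $\epsilon$ times their distance from the ends, using $O(1/\epsilon)$ blocks for each dyadic distance. A block of $n$ sites has norm at most $C\sqrt n$. The norm of a positive matrix is at most the sum of the norms of its diagonal blocks, so $\lambda_0\le C\sqrt L$. Lastly, $\rho^{B,L}_{xx}\ge(\rho^{B,L}_{xy})^2$ at a fixed large $r$ shows that $cL\le N_b\le L$. This proves part (b) under (E).

\subsection{Quasiperiodic and slowly varying potentials}\label{sec:models}

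For the potentials \eqref{eq:V} we use Theorem 1.2 and Lemma 1.5 of Avila, Fayad and Krikorian \cite{AFK}. They state that for almost every energy with $\gamma=0$, the transfer matrix is analytically conjugate to a rotation by a $\theta$-dependent angle, and that its rotation number lies in any prescribed set of full measure. As $\omega$ is Diophantine, a further conjugation, found by Fourier series, makes the angle constant. So for almost every $\mu\in\Sigma_e$ there is a solution with unit current of the form
\[
\psi_n=e^{ik_0n}U(\theta+n\omega),\qquad \dist(k_0/\pi+j\omega,\mathbb Z)\ge c(1+|j|)^{-2}\quad(j\in\mathbb Z),
\]
with $U$ analytic and periodic. Expanding $U^2$ in a Fourier series and summing the geometric series proves (E), uniformly in $\theta$. Also $(t_y-t_x)/r\to\frac12\int|U|^2$ uniformly.

Multiplying $\psi$ by a phase conjugates $K_n^\pm$ by a rotation and leaves all traces unchanged. Up to this rotation, the moments and Green functions defining $K_n^\pm$ are continuous functions of $\theta+n\omega$. The limits of Section \ref{sec:det} are uniform, so
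\[
\rho^B_{xy}=A^+(\theta+x\omega)A^-(\theta+y\omega)\,r^{-1/2}[1+o(1)]
\]
with continuous $A^\pm>0$. If $A^+$ and $A^-$ were not proportional, there would be a continuous real $g$ with $\int gA^\pm=\pm1$. By equidistribution, $L^{-3/2}\sum_{n,m=1}^Lg(\theta+n\omega)\rho^B_{nm}\,g(\theta+m\omega)$ would then have a negative limit. This is impossible because $\rho^B$ is a positive matrix. Equation \eqref{eq:main} follows.

For part (c), identify vectors on $[1,L]$ with step functions on $[0,1]$. By Eq.~\eqref{eq:main} and the Schur test, $\rho^B/\sqrt L$ differs by $o(1)$ in norm from $A_L\mathcal KA_L$. Here $\mathcal K$ is the positive compact operator with kernel $|s-s'|^{-1/2}$, and $A_L$ multiplies by $A(\theta+\lceil Ls\rceil\omega)$. The nonzero eigenvalues are those of $\mathcal K^{1/2}A_L^2\mathcal K^{1/2}$. Since $A_L^2\to\int A^2$ weakly, this operator tends in norm to $\mathcal K\int A^2$.

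We now verify (E) for EAA$'$ by a WKB iteration, as is customary for slowly varying potentials \cite{Stolz}. Let $\mathcal S^j$ be the class of sequences whose $k$th differences are $O(n^{-0.3(j+k)})$ for all $k\ge0$. Then $V\in\mathcal S^0$, and $V(n)-\mu=2\cos k_n$ with $k_n$ in a compact subset of $(0,\pi)$. The ratio $m_n=\psi_{n+1}/\psi_n$ should solve
\[
m_n+1/m_{n-1}=V(n)-\mu .
\]
The choice $m_n=e^{ik_n}$ leaves a residual in $\mathcal S^1$. If the residual $e_n$ lies in $\mathcal S^j$, subtracting $e_n/(1-e^{-2ik_n})$ from $m_n$ moves it into $\mathcal S^{j+1}$. We iterate, for large $n$, until it is $O(n^{-3})$.

Let $\tilde\psi$ have these ratios. Its current $|\tilde\psi_n|^2\im m_n$ changes by a factor $1+O(n^{-3})$ per site. So the current has a positive limit, and $|\tilde\psi_n|$ is bounded above and below. Variation of constants gives an exact solution $\psi=\tilde\psi+O(n^{-2})$. The same iteration produces $z\in\mathcal S^0$ with $z_{n+1}m_n^2-z_n=1+O(n^{-3})$. Then $\sum\tilde\psi_n^2$ telescopes up to a summable error, and (E) holds on $n\geq0$ after normalization.

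To continue the potential, choose $V(0)$ so that $\im m_{-1}<1$, and then $V(-1)$ so that $|m_{-2}|=1$. For $n\le-2$ put $V(n)=\mu+2\re m_{-2}$. Then $\psi$ is a plane wave on the left, and (E) holds on $\mathbb Z$. The open chain $[1,L]$ is unaffected by this choice.

\section{Localized regime}\label{sec:loc}

\subsection{Decay of the Fermi projection}

Following Ref.~\cite{AG}, we use the fact that the contour in Eq.~\eqref{eq:sign} meets the spectrum only at the Fermi level. The Schur complement formula for the block $R_{\{x,y\}}$ gives
\begin{equation}\label{eq:schur}
|R(i\eta)_{xy}|=|\det R(i\eta)_{\{x,y\}}|\,e^{-\mathcal L(\eta)},\qquad \mathcal L(\eta)=\ln|\det(h_J-i\eta)|=\tfrac12\sum_j\ln(e_j^2+\eta^2),
\end{equation}
where $e_j$ are the eigenvalues of $h_J$. This holds on both the open and the infinite chain. Let $Z=2+L$ in the first case and $Z=2+|x|+|y|$ in the second. Consider the conditions
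\begin{equation}\label{eq:good}
\min_j|e_j|\ge Z^{-5},\qquad\sup_{\eta>0}\|R(i\eta)_{\{x,y\}}\|\le Z^5 .
\end{equation}
For each $\theta$ they fail on a set of $\mu$ of measure $O(Z^{-4})$. For the second condition this is the weak-$L^1$ bound for the maximal Cauchy transform of a finite measure. By the Borel-Cantelli lemma, for almost every $\mu$ they hold for all but finitely many $(x,y)$ and $(x,y,L)$. The exceptions only affect constants. Since $\mathcal L$ is increasing and $\|R(i\eta)\|\le1/\eta$, Eqs.~\eqref{eq:sign}, \eqref{eq:schur} and \eqref{eq:good} give $|P_{xy}|\le CZ^5e^{-\mathcal L(0)}$.

To estimate $\mathcal L(\eta)$ for $0<\eta\le2$ we use Eq.~\eqref{eq:schur} on the infinite chain. There $R_{xy}=R_{xx}\prod_{n=x+1}^ym(\theta+n\omega)$, where $m$ is the Green function of a half-line at its first site, and $\int\ln|m|\,d\theta=-\gamma(\mu+i\eta)$. The numbers $|m|$, $|R_{xx}|$ and the singular values of $R_{\{x,y\}}$ lie between $c\eta$ and $1/\eta$. By the resolvent identity, $\ln|m|$ is Lipschitz in $\theta$ with constant $C\eta^{-3}$. A Diophantine rotation has discrepancy $O(r^{-4b})$ for some $0<b<1/4$, so Koksma's inequality \cite{KN} gives
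\[
\mathcal L(\eta)=r\gamma(\mu+i\eta)+O(\eta^{-3}r^{1-4b}).
\]
At almost every $\mu$ the function $\nu$ has a finite derivative, and the Thouless formula then gives $\gamma(\mu+i\eta)=\gamma(\mu)+O(\eta)$. For $\eta=r^{-b}$, both $\mathcal L(\eta)$ and $\mathcal L(2\eta)$ are thus $r\gamma(\mu)+O(r^{1-b})$. Comparing the sums in Eq.~\eqref{eq:schur} term by term, separately for $|e_j|\ge\eta$ and $Z^{-5}\le|e_j|<\eta$, we find
\[
\mathcal L(\eta)-\mathcal L(0)\le C\,[\mathcal L(2\eta)-\mathcal L(\eta)]\ln Z .
\]
Hence Eq.~\eqref{eq:good} implies, with $C$ independent of $\theta$,
\begin{equation}\label{eq:P}
|P_{xy}|\le\exp[-\gamma(\mu)r+Cr^{1-b}\ln Z].
\end{equation}
Young's inequality gives $Cr^{1-b}\ln Z\le\epsilon r+C_\epsilon\ln^pZ$ with $p=1/b$. Summing over entries, we see that the block $P_{[y,\infty),(-\infty,x]}$ is Hilbert-Schmidt and that its norm obeys the bound \eqref{eq:loc}.

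\subsection{Decay of the bosonic density matrix}

Bounds on string determinants by off-diagonal blocks go back to Sims and Warzel \cite{SW}. The following version loses nothing in the rate. The self-adjoint operator $G_{(x,\infty)}$ squares to the identity minus a compact operator, so it is Fredholm with index zero. Adding the column $x$ raises the index to one. There is therefore a unit vector $f$ supported in $[x,\infty)$ for which $Gf$ is supported in $(-\infty,x]$. On the open chain this is dimension counting.

Let $\varepsilon=\|G_{[y,\infty),(-\infty,x]}\|$. Since $f=G(Gf)$, the part of $f$ in $[y,\infty)$ has norm at most $\varepsilon$. The remaining part has norm at least $\sqrt{1-\varepsilon^2}$, and its image under $G_{[x+1,y],[x,y-1]}$ has norm at most $\varepsilon$. All singular values of this matrix are at most one. So Eq.~\eqref{eq:LSM} gives $2\rho^B_{xy}\le\min(1,\varepsilon/\sqrt{1-\varepsilon^2})\le\sqrt2\,\varepsilon$, that is,
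\[
|P_{xy}|\le\rho^B_{xy}\le\sqrt2\,\|P_{[y,\infty),(-\infty,x]}\| .
\]
This proves Eq.~\eqref{eq:loc}. The bound on $\lambda_0$ follows from $\lambda_0\le\max_n\sum_m\rho^{B,L}_{nm}$ and $\rho^{B,L}_{nm}\le1$.

\subsection{Optimality of the rate}

We adapt Kohn's relation between decay and analyticity \cite{Kohn}. All but countably many points of the spectrum are limits of the spectrum from both sides. Let $\mu$ be such a point, and suppose Eq.~\eqref{eq:loc} holds with a rate above $\gamma(\mu)$. By Eq.~\eqref{eq:LSM}, there is $\gamma_1>\gamma(\mu)$ such that $|P_{nm}|\le C_\epsilon e^{\epsilon|n|-\gamma_1|n-m|}$ for every $\epsilon>0$.

Choose $\gamma(\mu)<\gamma_2<\gamma_1$. By the uniform upper bound for uniquely ergodic cocycles \cite{Furman}, the transfer matrix over some $n_0$ sites has norm below $e^{\gamma_2n_0}$ for all $\theta$. This persists at nearby energies. For small $|E|$, a basis $u^1,u^2$ of solutions of $hu=Eu$ with fixed initial data and unit Wronskian is therefore $O(e^{\gamma_2|n|})$. So $Pu^j$ is well defined, is again a solution, and depends continuously on $E$.

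Let $\mathcal R_{nm}=u_n^1u_m^2-u_n^2u_m^1$ for $n>m$ and $\mathcal R_{nm}=0$ otherwise. This matrix is a two-sided inverse of $h-E$. By its triangular form and $\gamma_2<\gamma_1$, the sums in $\mathcal R(h-E)P\mathcal R=\mathcal RP(h-E)\mathcal R$ converge absolutely. Hence $P$ commutes with $\mathcal R$, and so with $\mathcal R-\mathcal R^T=u^1\otimes u^2-u^2\otimes u^1$. Comparing coefficients of $u^j\otimes u^k$ shows that $P$ acts on the solution space as a scalar, which is continuous in $E$. By the eigenfunction expansion, this scalar equals $\chi(E\le0)$ almost everywhere with respect to the spectral measure. Since the spectrum accumulates from both sides, this contradicts continuity and proves Theorem \ref{th:loc}(b).

\section{Entanglement entropy}\label{sec:ent}

The entropy is the sum of the binary entropies of the eigenvalues $\nu_j$ of $P_D$ \cite{Jin}. The singular values of $P_{D^c,D}$ are $\varsigma_j=\sqrt{\nu_j(1-\nu_j)}$. Thus $S_D=\sum_j\mathsf s(\varsigma_j)$, where $\mathsf s$ is increasing and Lipschitz, with $\mathsf s(0)=0$. We continue $\mathsf s$ as a constant beyond $\frac12$. By Mirsky's inequality \cite{Bhatia}, a change of the matrix by $O(1)$ in trace norm changes this sum by $O(1)$.

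In the localized regime, the average of $S_D$ over $\theta$ is therefore at most $C\sum_{r\geq1}r\int|P_{0r}|\,d\theta$. Let $\pi_r(\mu)$ be the measure of the set of $\theta$ on which Eq.~\eqref{eq:good} fails for $(x,y)=(0,r)$. We have $\int\pi_r\,d\mu\le Cr^{-4}$, so $\sum_rr\pi_r<\infty$ for almost every $\mu$. Together with Eq.~\eqref{eq:P} this proves Theorem \ref{th:loc}(c).

Now assume (E), take $D=I$, and insert Eq.~\eqref{eq:G} into $P_{D^c,D}$. The error term has bounded trace norm, since its row at distance $j$ from $D$ has norm $O(j^{-3/2})$. In the main term write $|t_m-t_n|^{-1}=\int_0^\infty e^{-\eta|t_m-t_n|}d\eta$. For each side of $D$ the integrand has rank at most two. Its trace norm is $O(\sqrt{\ell/\eta})$ for $\eta<1/\ell$ and $O(e^{-c\eta})$ for $\eta>1$, so we may drop both ranges. For the other $\eta$, all columns beyond the midpoint of $D$ contribute $O(\eta^{-1}e^{-c\eta\ell})$, so we may drop or add them.

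The two ends of $D$ thus decouple. The left end contributes the singular values of $U_-\Omega U_+^T/2\pi$, and the right end is analogous. Here $\Omega$ is the $2\times2$ matrix with $u^T\Omega u'=\det(u,u')$. The operators $U_-$ and $U_+$ map $L^2([-T,0],ds;\R^2)$ to sequences on $n<x$ and $n\ge x$, with kernel $\sqrt\eta\,e^{-\eta|t_n-t_x|}u_n^T$.

By Eq.~\eqref{eq:detB} and summation by parts,
\[
(U_\pm^TU_\pm)(s,s')=\frac{\mathbf 1}{2\cosh[(s-s')/2]}+\sqrt{\eta\eta'}\,(\eta+\eta')\int_0^\infty q_\pm(t)\,e^{-(\eta+\eta')t}dt
\]
with bounded matrices $q_\pm$. Call the first operator $\mathcal C$. The second kernel and all its derivatives in $s,s'$ are $O(e^{(s+s')/2})$. It is thus the restriction of a kernel with uniformly bounded Schwartz seminorms, and the square roots of its singular values have a bounded sum. For positive operators one has $\|X^{1/2}-X'^{1/2}\|_1\le\tr|X-X'|^{1/2}$ \cite{Bhatia}, so $\||U_\pm|-\mathcal C^{1/2}\|_1\le C$. The singular values of $U_-\Omega U_+^T$ are those of $|U_-|\Omega|U_+|$, which we may now replace by $\mathcal C\Omega$.

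Periodizing the kernel of $\mathcal C$ with period $T$ adds smooth, exponentially decaying Hankel kernels, at a cost $O(1)$ in trace norm. The singular values of $\mathcal C\Omega/2\pi$ then become $\varsigma=1/(2\cosh\pi\xi)$ with $\xi\in2\pi\mathbb Z/T$, each occurring twice. They correspond to $\nu=1/(1+e^{2\pi\xi})$, whose binary entropy has integral $\pi/6$ over $\xi$. Adding the two ends,
\[
S_D=4\cdot\frac T{2\pi}\cdot\frac\pi6+O(1)=\frac13\ln L_D+O(1).
\]
This completes the proofs of all three theorems.

\section{Summary \& Discussion}

We have shown that for hard-core bosons in an analytic Diophantine potential, the number $\gamma(\mu)$ decides the nature of the ground state at almost every chemical potential. If it vanishes, the exponents are those of the clean chain, and the potential survives only in the amplitude $A$. For these $\mu$, fitted exponents above $1/2$ are finite-size effects. If it is positive and $\mu$ is in the spectrum, it is the inverse correlation length.

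The proofs also explain why the filled states do not matter. The Fermi projection is an integral of the Green function along the vertical line through $\mu$. By the Thouless formula the Lyapunov exponent increases along this line, so the slowest decay occurs at $\mu$ itself. In the insulator the string does not change this rate. In the quasi-condensate each energy scale between $1/r$ and the bandwidth contributes equally to $\ln\rho^B$, and energies at a finite distance from $\mu$ affect only the amplitudes at the two endpoints.

Several questions remain open. We have not located $\Sigma_e$ and $\Sigma_l$ for particular models, which is a single-particle problem, and for EAA$'$ we have treated only the extended side. Theorems \ref{th:ext} and \ref{th:loc} exclude a null set of chemical potentials. They therefore say nothing about a Fermi level exactly at a mobility edge, or in the spectrum of the critical AA model, where numerics indicate non-universal exponents \cite{Riche}. Finally, our method relies on the free-fermion mapping and does not cover finite on-site repulsion.

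\end{document}
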